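\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[text={6.3in,8.5in},centering,letterpaper]{geometry}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\circle}{{\mathbb S}^1}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Concordant boundary links need not be boundary concordant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} In every odd dimension, and for every number of components greater than one, there are infinitely many boundary links that are concordant but pairwise not boundary concordant. For two-component boundary links in $S^3$ we define a signature function on the unit circle that is invariant under boundary concordance, and we determine exactly which pairs of functions belong to concordant links.
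\end{abstract}

\maketitle

\section{Introduction}

An ordered, oriented link of $m$ copies of $S^n$ in $S^{n+2}$ is a {\it boundary link} if its components bound disjoint connected Seifert surfaces $V_1, \ldots, V_m$. Two boundary links are {\it boundary concordant} if there are such surfaces $V_i$ and $V_i'$, and a concordance $C_1 \cup \cdots \cup C_m$, for which the closed manifolds $V_i \cup C_i \cup -V_i'$ bound disjoint oriented hypersurfaces in $S^{n+2} \times [0,1]$. Forgetting the hypersurfaces gives a map
$$B(n,m) \longrightarrow C(n,m)$$
from boundary concordance classes of boundary links to concordance classes of links.

Cappell and Shaneson~\cite{cappell-shaneson} described $B(n,m)$ in high dimensions by homology surgery. Ko~\cite{ko} restated the answer in terms of Seifert matrices, and Sheiham~\cite{sheiham} found complete invariants for the resulting Witt group. What this classification says about concordance depends on the map above. Cochran and Orr~\cite{cochran-orr} proved that the map is not onto when $n$ is odd and $m \ge 2$. To our knowledge, whether it is one-to-one has remained open; see~\cite{friedl, sheiham} for discussions of the problem. It is one-to-one if $m=1$, and also if $n$ is even, since $B(n,m)$ is then a single point~\cite{cappell-shaneson}.

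We show that injectivity fails in all remaining cases.

\begin{theorem}\label{thm:main} Let $n \ge 1$ be odd and let $m \ge 2$. There is an infinite family of $m$--component boundary links in $S^{n+2}$, all concordant, no two of which are boundary concordant. This remains true if the Seifert surfaces in the definition of boundary concordance are allowed to have closed components.
\end{theorem}

In the classical dimension we can say more. To each two-component boundary link $L \subset S^3$ we attach an integer-valued step function $\sigma_L$ on the unit circle $\circle \subset \cc$, its {\it dihedral signature function}. Following Livingston~\cite{livingston}, call a step function {\it balanced} if each value is the mean of the two one-sided limits, and let the {\it jump} $J(\alpha)$ be half the change in value as $\alpha$ is crossed counterclockwise.

\begin{theorem}\label{thm:pairs} Let $\sigma$ and $\sigma'$ be balanced integer-valued step functions on $\circle$. There are concordant two-component boundary links $L, L' \subset S^3$ with $\sigma_L = \sigma$ and $\sigma_{L'} = \sigma'$ if and only if:
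\begin{enumerate}
\item Each function is invariant under complex conjugation.\vskip.05in
\item Each function takes an even value at $1$.\vskip.05in
\item Every discontinuity of either function is a root of some $\delta \in \zz[t]$ with $\delta(1)$ odd.\vskip.05in
\item For each function, the jumps at Galois conjugate points of $\circle$ have the same parity.\vskip.05in
\item There are odd integers $d$ and $d'$ such that $\sigma(\omega^d) = \sigma'(\omega^{d'})$ for all $\omega \in \circle$.
\end{enumerate}
The links can be chosen to be boundary concordant if and only if, in addition, $\sigma = \sigma'$.
\end{theorem}

The construction used in the proof applies to any given link, with the following result.

\begin{corollary}\label{cor:fiber} If $\sigma_L$ is not constant, then the concordance class of $L$ contains infinitely many boundary concordance classes.
\end{corollary}

The simplest example consists of two untwisted parallel copies of the trefoil.

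The model for Theorem~\ref{thm:pairs} is Livingston's characterization of the signature functions of knots~\cite{livingston}, and the realization of Conditions (1)--(4) uses his method. He compares three knots, each obtained by a single surgery, whose polynomials are $\delta$, $\eta$ and $\delta\eta$, where the auxiliary polynomial $\eta$ has a root between two chosen roots of $\delta$. This separates the jump at one root from the jumps at its conjugates. Condition (5) has no counterpart for knots. The variable in the signature function of a knot is the holonomy of a meridian, which a concordance preserves. Our variable is an eigenvalue of a product of two meridians, and a concordance can conjugate one factor while fixing the other.

Several other ingredients have antecedents. Levine~\cite{levine-eta} and Friedl~\cite{friedl} developed the $\rho$--invariants of boundary links, and obtained concordance invariants from representations associated to $p$--groups. The rescaling of signature functions by an integer ``complexity'' is due to Cochran and Orr~\cite{cochran-orr}; see also Cha and Ko~\cite{cha-ko}. Bands that follow words in the meridians, and endomorphisms of the free group, appear in the study of homology boundary links~\cite{cochran-levine, cochran-orr2}. Our observation is that a concordance between two boundary links can induce an endomorphism that is not onto, and that signatures detect this.

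The set $C(n,m)$ is not a group under connected sum, so Theorem~\ref{thm:main} does not produce a slice boundary link that fails to be boundary slice. That special case of the injectivity problem, studied for Bing doubles in~\cite{clr, cimasoni}, is not settled here.

\section{Definition of the dihedral signature function}\label{sec:def}

We work in the smooth category. From now on $n$ is odd and links have two components, unless stated otherwise. Let $F$ be the free group on $x$ and $y$, and let $\pi_L$ be the group of a link $L$. An {\it $F$--structure} on $L$ is a homomorphism $f \colon \pi_L \to F$ that sends some meridians of the first and second components to $x$ and $y$. A link has an $F$--structure if and only if it is a boundary link~\cite{gutierrez, smythe}; one is obtained from disjoint connected Seifert surfaces by the Pontryagin--Thom construction.

\begin{lemma}\label{lem:factor} If $f$ is an $F$--structure, then every homomorphism from $\pi_L$ to a residually nilpotent group factors through $f$. If $n=1$, then $f$ kills the longitudes.
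\end{lemma}
\begin{proof} The chosen meridians define $\mu \colon F \to \pi_L$ with $f\mu = \mathrm{id}$. Since $\mu$ is onto on $H_1$, it is onto modulo each term $\gamma_c \pi_L$ of the lower central series. Let $f(g) = 1$ and write $g \equiv \mu(w)$ modulo $\gamma_c\pi_L$. Applying $f$ shows that $w \in \gamma_c F$, so $g \in \gamma_c \pi_L$. This holds for all $c$, proving the first claim.

A longitude commutes with its meridian, so its image is a power of the corresponding generator. Its exponent sum in that generator is zero.
\end{proof}

Let $M_L$ be the closed manifold obtained by surgery on $L$, with zero framings if $n=1$. By Lemma~\ref{lem:factor}, $f$ is defined on $\pi_1(M_L)$. Surgery along a concordance $C$ from $L$ to $L'$ gives a homology cobordism $W_C$ from $M_L$ to $M_{L'}$. If $L$ is a boundary link, the lemma also shows that every homomorphism from the group of $C$ to $F$ is defined on $\pi_1(W_C)$.

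For a closed oriented odd-dimensional manifold $M$ and a representation $\theta \colon \pi_1(M) \to U(k)$, Atiyah, Patodi and Singer~\cite{aps} define a real number $\rho(M,\theta)$. It depends only on the conjugacy class of $\theta$ and is additive under direct sums. With a suitable sign convention, whenever $(M,\theta)$ bounds $(W,\theta)$ we have
\begin{equation}\label{eq:aps}
\rho(M,\theta) = \sign_\theta(W) - k \sign(W),
\end{equation}
where $\sign_\theta$ is the signature with twisted coefficients. Given an $F$--structure $f$ on $L$ and a representation $\theta \colon F \to U(2)$, we write $\rho_L(\theta) = \rho(M_L, \theta f)$.

Let $D = \langle x, y \mid x^2, y^2 \rangle$ be the infinite dihedral group, and put $t = xy$. This group is residually nilpotent. The elements outside $\langle t \rangle$ are called {\it reflections}. For $\omega \in \circle$, define a representation of $D$, and hence of $F$, by
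$$\theta_\omega(x) = \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}, \qquad \theta_\omega(y) = \begin{pmatrix} 0 & \omega^{-1} \\ \omega & 0 \end{pmatrix}, \qquad \text{so that} \quad \theta_\omega(t) = \begin{pmatrix} \omega & 0 \\ 0 & \omega^{-1} \end{pmatrix}.$$

Suppose that $\xi \colon F \to D$ sends $x$ and $y$ to reflections. Then $\xi(xy) = t^d$ for an integer $d$, the {\it degree} of $\xi$. The degree is odd exactly when $\xi(x)$ and $\xi(y)$ are not conjugate, and it is $\pm 1$ exactly when $\xi$ is onto. Conjugating by a diagonal matrix, and by $\theta_\omega(x)$, gives the equivalences
\begin{equation}\label{eq:degree}
\theta_\omega \xi \cong \theta_{\omega^d}, \qquad \theta_{\omega^{-1}} \cong \theta_\omega.
\end{equation}
We write $\zz_-$ for the integers with the action of $D$ in which reflections act by $-1$.

\begin{lemma}\label{lem:generic} Let $(W,W_0)$ be a finite CW pair with $W$ connected and $H_*(W,W_0;\zz) = 0$.
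\begin{enumerate}
\item[(a)] For any $g \colon \pi_1(W) \to F$, we have $H_*(W,W_0;\theta g) = 0$ for almost every $\theta \in \mathrm{Hom}(F,U(2)) = U(2)^2$.
\item[(b)] For any $h \colon \pi_1(W) \to D$, the homology and cohomology groups of $(W,W_0)$ with coefficients in $\zz_-$ are finite of odd order, and $H_*(W,W_0;\theta_\omega h) = 0$ for all but finitely many $\omega$.
\end{enumerate}
If $W$ is a homology cobordism and $W_0$ is one end, then for these representations the two ends have the same $\rho$--invariant.
\end{lemma}
\begin{proof} In both cases the twisted boundary matrices depend real analytically on a parameter in a connected manifold. Suppose the complex is acyclic for one value of the parameter. Away from the zeros of a nonzero product of minors, the ranks of the boundary maps are at least as large as they are for that value, so the complex is again acyclic. It is therefore enough to find one such value. In (a), take the trivial representation.

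In (b), the chain and cochain complexes with coefficients in $\zz_-$ reduce modulo 2 to the untwisted complexes with coefficients in $\zz/2$, which are acyclic. This proves the first claim. Since $\theta_1$ is the sum of the trivial representation and $\zz_- \otimes \cc$, we can take $\omega = 1$.

For the last statement, the twisted and untwisted homology of $W$ both come from the boundary. Both intersection forms thus vanish, and~\eqref{eq:aps} applies.
\end{proof}

Now let $n=1$ and fix an $F$--structure on $L$. Since $\Omega_3(S^1 \vee S^1) = 0$, the manifold $M_L$ bounds a connected 4--manifold $N$ over $F$. After surgery on circles we can assume that $\pi_1(N) = F$. Then $H_1(M_L) \to H_1(N)$ is an isomorphism. By duality, $H_3(N) = 0$ and $H_2(N)$ is free with unimodular intersection form. Since $H_2(F) = 0$, a basis of $H_2(N)$ is represented by spheres $e_1, \ldots, e_r$. Let $A$ be their equivariant intersection matrix, a hermitian matrix over $\zz[F]$. Its augmentation $A_0$ is unimodular.

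The loops $x,y$ and the spheres $e_i$ define a homology equivalence from a wedge of circles and spheres to $N$. Apply Lemma~\ref{lem:generic}(b) to its mapping cylinder. For all but finitely many $\omega$, the spheres identify $H_2(N;\theta_\omega)$ with $\cc^{2r}$, and so
\begin{equation}\label{eq:matrix}
\rho_L(\theta_\omega) = \sign \theta_\omega(A) - 2 \sign A_0.
\end{equation}

The determinant of $\theta_\omega(A)$ equals $\Delta(\omega)$ for a Laurent polynomial $\Delta$ with integer coefficients. From the splitting of $\theta_1$ we see that $\Delta(1) \equiv (\det A_0)^2 \equiv 1 \pmod 2$. In particular $\Delta \ne 0$, and the right side of~\eqref{eq:matrix} is a step function. We define $\sigma_L$ to be the unique balanced step function that agrees with $\omega \mapsto \rho_L(\theta_\omega)$ outside a finite set.

\begin{lemma}\label{lem:rescale} Suppose that $h \colon \pi_1(M_L) \to D$ sends meridians to reflections. Then $h = \xi f$ for some $\xi \colon F \to D$. If $d$ is the degree of $\xi$, then $\rho(M_L, \theta_\omega h) = \sigma_L(\omega^d)$ for all but finitely many $\omega$, provided $d \ne 0$. If $h$ is onto, then $\rho(M_L, \theta_\omega h) = \sigma_L(\omega)$ for all but finitely many $\omega$.
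\end{lemma}
\begin{proof} Combine Lemma~\ref{lem:factor} with~\eqref{eq:degree}.
\end{proof}

In particular, $\sigma_L$ does not depend on the choice of $F$--structure.

\section{Proof of necessity}

Let $L$ and $L'$ be concordant two-component boundary links in $S^3$. The first four conditions of Theorem~\ref{thm:pairs} are verified much as they are for knots.\vskip.05in

\noindent{\bf Condition 1:} This follows from the second equivalence in~\eqref{eq:degree}.\vskip.05in

\noindent{\bf Condition 2:} If $\Delta(\omega) \ne 0$, then $\theta_\omega(A)$ is nonsingular of even size, so $\sigma_L(\omega)$ is even by~\eqref{eq:matrix}. This applies to $\omega = 1$. It also shows that all values and jumps of $\sigma_L$ are integers.\vskip.05in

\noindent{\bf Condition 3:} The signature of $\theta_\omega(A)$ is locally constant where $\Delta(\omega) \ne 0$, and $\Delta(1)$ is odd.\vskip.05in

\noindent{\bf Condition 4:} The jump at $\alpha$ is the drop in the number of negative eigenvalues of $\theta_\omega(A)$ as $\omega$ crosses $\alpha$. It is odd exactly when the real-valued function $\Delta(\omega)$ changes sign, that is, when $\alpha$ is a root of $\Delta$ of odd multiplicity. Galois conjugates have the same multiplicity.\vskip.05in

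\noindent{\bf Condition 5:} Let $W = W_C$ for a concordance $C$ from $L$ to $L'$. Let $\pi_1(W)$ act on $\zz_-$ with all meridians acting by $-1$. Writing $D = \langle t \rangle \rtimes \langle x \rangle$, we identify homomorphisms to $D$ that send meridians to reflections with crossed homomorphisms to $\zz_-$. Let $c$ be the crossed homomorphism given by $\pi_1(M_L) \to F \to D$. In the exact sequence
$$H^1(W;\zz_-) \to H^1(M_L;\zz_-) \to H^2(W,M_L;\zz_-),$$
the last group has odd order $d$, by Lemma~\ref{lem:generic}(b). Thus the class of $dc$ extends over $W$. Coboundaries extend as well, so $dc$ itself extends.

We obtain $h \colon \pi_1(W) \to D$ whose restriction to $M_L$ has degree $d$. The meridians of $L'$ are conjugate in $\pi_1(W)$ to those of $L$, so they too are sent to two nonconjugate reflections. The restriction of $h$ to $M_{L'}$ therefore has odd degree $d'$. By Lemmas~\ref{lem:generic} and~\ref{lem:rescale}, $\sigma_L(\omega^d) = \sigma_{L'}(\omega^{d'})$ outside a finite set. Both sides are balanced, so they agree everywhere.\vskip.05in

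\noindent{\bf Boundary concordance:} Suppose that $C$ is a boundary concordance. The Pontryagin--Thom construction, applied to the hypersurfaces, gives a map $\pi_1(W) \to F$ that is onto when restricted to either end. Composing with $F \to D$ and applying Lemmas~\ref{lem:generic} and~\ref{lem:rescale} yields $\sigma_L = \sigma_{L'}$.

\section{Proof of sufficiency}

\subsection{Background}
We need two geometric constructions and one arithmetic fact. The first construction works in every odd dimension. For $w \in F$, let $\varphi_w$ be the endomorphism of $F$ given by
$$\varphi_w(x) = x, \qquad \varphi_w(y) = wyw^{-1}.$$

\begin{lemma}\label{lem:band} Let $f$ be an $F$--structure on $L \subset S^{n+2}$ and let $w \in F$. There is a link $L^w$ with an $F$--structure $f^w$, a concordance $C$ from $L$ to $L^w$, and a homomorphism $g \colon \pi_1(W_C) \to F$ that restricts to $\varphi_w f$ on $M_L$ and to $f^w$ on $M_{L^w}$.
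\end{lemma}
\begin{proof} Let $O$ be a trivial two-component link split from $L$. Identify its group with $F$, so that the group of $L \cup O$ is $\pi_L * F$. Let $\mu_1$ and $\mu_2$ be meridians of $L$ with $f(\mu_1) = x$ and $f(\mu_2) = y$. The elements $\nu_1 = x$ and $\nu_2 = wyw^{-1}$ of the second free factor are meridians of $O$.

Each of these four meridians is specified by a path from the base point to the link. Joining the paths for $\mu_i$ and $\nu_i$ gives an arc from the $i$th component of $L$ to the $i$th component of $O$. By general position, the two arcs can be made embedded and disjoint. Let $L^w$ be the result of taking oriented connected sums along them.

The births of the components of $O$, followed by the two saddles, form a concordance $C$ from $L$ to $L^w$. Its exterior is built from that of $L$ by adding a 1--handle for each birth and a 2--handle for each saddle. Its group is
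$$(\pi_L * F) / \langle\!\langle \mu_1 \nu_1^{-1},\ \mu_2 \nu_2^{-1} \rangle\!\rangle.$$
The map that equals $\varphi_w f$ on $\pi_L$ and the identity on $F$ kills both relators, and so defines $g$. The loops $x$ and $y$ can be chosen to miss the two arcs. They are then meridians of $L^w$, and $g$ sends them to $x$ and $y$. Hence the restriction $f^w$ of $g$ is an $F$--structure.
\end{proof}

\begin{lemma}\label{lem:power} For every two-component boundary link $L \subset S^3$ and every odd $d$, there is a boundary link concordant to $L$ whose dihedral signature function is $\sigma_L(\omega^d)$.
\end{lemma}
\begin{proof} Write $d = 2e+1$ and take $w = (yx)^e$. In $D$ we have $w = t^{-e}$, so $\varphi_w(xy)$ maps to $x t^{-e} y t^{e} = t^{2e+1}$. Now apply Lemmas~\ref{lem:generic} and~\ref{lem:rescale} to the concordance of Lemma~\ref{lem:band}.
\end{proof}

This proves Corollary~\ref{cor:fiber}, since $\sigma_L(\omega^d)$ has $|d|$ times as many discontinuities as $\sigma_L$.

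The next lemma takes the place of the unknotting number one knots used in~\cite{livingston}. Its proof adapts the surgery construction of Levine~\cite{levine-poly}. Call $\delta \in \zz[t,t^{-1}]$ {\it admissible} if $\delta(t) = \delta(t^{-1})$ and $\delta(1) \equiv 1 \pmod 4$. Such a polynomial is real-valued on $\circle$. Let $\chi_\delta$ be the balanced step function that equals $0$ where $\delta > 0$ and $2$ where $\delta < 0$.

\begin{lemma}\label{lem:rankone} If $\delta_1, \ldots, \delta_r$ are admissible and $\epsilon_1, \ldots, \epsilon_r \in \{\pm 1\}$, then there is a two-component boundary link $L \subset S^3$ with $\sigma_L = -\sum_i \epsilon_i \chi_{\delta_i}$.
\end{lemma}
\begin{proof} Let $\delta$ be admissible. For a positive integer $q$, put
$$b = \frac{1 - \delta(1)}{4} + q(2 - t - t^{-1}) \in \zz[t,t^{-1}].$$
The polynomial $\delta - \delta(1)$ is divisible by $2 - t - t^{-1}$, so for large $q$ we have $\delta + 4b \ge 1$ on $\circle$. Fix such a $q$. Setting $t = xy$, define
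$$a = \delta + 2b + bx + x^{-1}b \in \zz[F].$$
This element is hermitian and has augmentation 1. Symmetric polynomials in $t$ are sent to scalars by $\theta_\omega$, so
$$\theta_\omega(a) = \big(\delta(\omega) + 2b(\omega)\big) I + 2b(\omega)\theta_\omega(x).$$
The eigenvalues are $\delta(\omega)$ and $\delta(\omega) + 4b(\omega) > 0$. Thus $\sign \theta_\omega(a) - 2 = -\chi_\delta(\omega)$ away from the roots of $\delta$.

Let $a_i$ be the element obtained in this way from $\delta_i$. Since $F$ has no elements of order two, $\epsilon_i a_i$ is the sum of an integer and terms $\pm(u + u^{-1})$ with $u \in F$, $u \ne 1$. Let $O$ be the trivial two-component link, so that $M_O$ bounds $N_0 = \natural_2 (S^1 \times B^3)$. Begin with an $r$--component unlink in a ball missing $O$. For each term $\pm(u+u^{-1})$ of $\epsilon_i a_i$, push a finger of the $i$th component around a loop representing $u$, and then through that component with the indicated sign. Call the resulting link $\Gamma$.

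The linking numbers of $\Gamma$ are zero, so by~\cite{murakami-nakanishi} it can be converted into an unlink of $S^3$ by delta moves. A delta move takes place in a neighborhood of a tripod with its ends on $\Gamma$, so each move can be performed in a ball missing $O$. The move is realized by two crossing changes of opposite sign between the same two arcs in that ball, and these make canceling contributions to equivariant intersection numbers. We may therefore assume that $\Gamma$ is an unlink in $S^3$.

Attach 2--handles to $N_0$ along $\Gamma$ with framings $\epsilon_i$, and call the result $N$. Blowing down $\Gamma$ shows that $\partial N = M_L$ for a link $L \subset S^3$. The components of $\Gamma$ are null-homotopic in the complement of $O$, so $\pi_1(N) = F$ and the inclusion of $M_L$ defines an $F$--structure. The cores of the handles, together with the homotopies just described, are immersed spheres forming a basis of $H_2(N)$. Their matrix $A$ is diagonal. The $i$th entry agrees with $\epsilon_i a_i$ except possibly in its constant term, and both have augmentation $\epsilon_i$, so they are equal. The lemma follows from~\eqref{eq:matrix}.
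\end{proof}

\begin{lemma}\label{lem:descend} Let $\tau$ be a balanced integer-valued step function and let $d > 0$. If $\tau(\omega^d)$ satisfies Conditions (1)--(4), then so does $\tau$.
\end{lemma}
\begin{proof} Conditions (1) and (2) are clear. For the other two, note that the jump of $\tau(\omega^d)$ at $\alpha$ equals the jump of $\tau$ at $\alpha^d$.

Expanding polynomials in powers of $t-1$ shows that $\alpha$ is a root of some $\delta \in \zz[t]$ with $\delta(1)$ odd if and only if $\alpha \ne 1$ and some odd multiple of $(1-\alpha)^{-1}$ is an algebraic integer. If $\beta$ is a discontinuity of $\tau$, then each $d$th root $\alpha$ of $\beta$ has this property. Since $1 - \beta = \prod_{\alpha^d = \beta} (1-\alpha)$, so does $\beta$. This proves (3).

A Galois automorphism that takes $\beta \in \circle$ to $\beta' \in \circle$ takes a $d$th root of $\beta$ to a $d$th root of $\beta'$, and both roots lie on $\circle$. This proves (4).
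\end{proof}

\subsection{Proof of sufficiency}
We first realize a single function, by the argument of~\cite{livingston}.

\begin{theorem}\label{thm:single} Every balanced integer-valued step function $\sigma$ satisfying Conditions (1)--(4) equals $\sigma_L$ for some two-component boundary link $L \subset S^3$.
\end{theorem}
\begin{proof} Let $\mathcal{G}$ be the group of functions generated by the $\chi_\delta$ with $\delta$ admissible. By Lemma~\ref{lem:rankone}, it suffices to show that $\sigma \in \mathcal{G}$.

Let $\alpha$ be a discontinuity of $\sigma$. By (3) and Gauss's lemma, the primitive minimal polynomial of $\alpha$ takes an odd value at 1. In particular $\alpha \ne \pm 1$. This polynomial also vanishes at $\alpha^{-1} = \overline{\alpha}$, so it is palindromic of even degree. After multiplication by $\pm t^k$ it becomes an admissible polynomial $\delta$. Its roots are simple, so $\chi_\delta$ has jump $\pm 1$ at each root on $\circle$ and has no other jumps. By (4), after subtracting finitely many such functions from $\sigma$, we can assume that all jumps are even.

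Let $\alpha_1, \ldots, \alpha_k$ be the roots of $\delta$ on the upper semicircle, in order of increasing argument, and put $\alpha_0 = 1$. Fix $i \ge 1$. Consider the admissible polynomials
$$\eta = p - q(2 - t - t^{-1}), \qquad p, q > 0, \quad p \equiv 1 \pmod 4.$$
The ratios $p/q$ are dense in the positive reals. We can thus choose $\eta$ to have a single root $\beta$ on the upper semicircle, lying strictly between $\alpha_{i-1}$ and $\alpha_i$. It is positive before $\beta$ and negative after $\beta$. Away from the roots of $\delta\eta$,
$$\chi_\eta + \chi_\delta - \chi_{\delta\eta} = \begin{cases} 4 & \text{if } \eta < 0 \text{ and } \delta < 0,\\ 0 & \text{otherwise,}\end{cases} \qquad
\chi_\eta - \chi_\delta + \chi_{\delta\eta} = \begin{cases} 4 & \text{if } \eta < 0 \text{ and } \delta > 0,\\ 0 & \text{otherwise.}\end{cases}$$
One of these two elements of $\mathcal{G}$ vanishes near $\beta$; call it $\psi_i$. Its jumps on the upper semicircle occur only at $\alpha_1, \ldots, \alpha_k$, where they are
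$$[0, \ldots, 0, 2, -2, 2, \ldots],$$
with the first nonzero entry in position $i$. Putting $\psi_{k+1} = 0$, we see that $\psi_i + \psi_{i+1}$ has jump 2 at $\alpha_i$ and no other jump on the upper semicircle.

Subtracting multiples of these functions removes all jumps of $\sigma$ on the upper semicircle, and hence by (1) all jumps. What remains is a constant, which is even by (2). The constant function 2 is $\chi_\delta$ for $\delta = -3$.
\end{proof}

Now suppose that $\sigma$ and $\sigma'$ satisfy Conditions (1)--(5). By (1) we can assume that $d$ and $d'$ are positive. Since power maps of $\circle$ are onto, we can also assume that they are relatively prime. The function $\sigma(\omega^d) = \sigma'(\omega^{d'})$ is invariant under rotation by both $d$th and $d'$th roots of unity. It therefore has the form $\tau(\omega^{dd'})$ for a balanced integer-valued step function $\tau$, and then
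$$\sigma(\omega) = \tau(\omega^{d'}), \qquad \sigma'(\omega) = \tau(\omega^{d}).$$
By Lemma~\ref{lem:descend} and Theorem~\ref{thm:single}, $\tau$ is the dihedral signature function of a boundary link. Lemma~\ref{lem:power} provides boundary links concordant to that link with functions $\sigma$ and $\sigma'$. If $\sigma = \sigma'$, we can use the same link twice. This completes the proof of Theorem~\ref{thm:pairs}.

\section{Proof of Theorem~\ref{thm:main}}

For $n=1$ and $m=2$, the first assertion follows from Theorem~\ref{thm:single} and Corollary~\ref{cor:fiber}. To treat all odd dimensions, and to allow closed components, we use all representations to $U(2)$.

It suffices to consider $m=2$. For larger $m$, add split unknotted components; a boundary concordance restricts to one for the first two components. With or without closed components, the hypersurfaces define a homomorphism $\pi_1(W_C) \to F$ sending the meridians of the first and second components to conjugates of $x$ and $y$. Call a concordance {\it special} if it admits such a homomorphism. Likewise, call an endomorphism of $F$ {\it special} if it sends $x$ and $y$ to conjugates of $x$ and $y$, respectively. We will find infinitely many concordant boundary links, no two of which are joined by a special concordance.

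For a knot $K \subset S^{n+2}$ and $\lambda \in \circle$, let $\rho_K(\lambda)$ be the $\rho$--invariant of $M_K$ for the character sending a meridian to $\lambda$. This function is bounded and piecewise continuous. Away from $\lambda = 1$ its jumps are, up to sign, those of the Levine--Tristram signature function~\cite{friedl, levine-eta}. In every odd dimension there are knots for which one of these jumps is nonzero~\cite{levine-cobordism, milnor}; for $n=1$ the trefoil is an example. Fix such a knot $K$. Since $\rho_K$ is not almost everywhere constant, it has a nonzero Fourier coefficient
$$c_j = \int_{\circle} \rho_K(z) z^{-j}\, dz$$
with $j \ne 0$, where $dz$ denotes Haar measure.

Let $L$ consist of two parallel copies of $K$, oriented alike, with linking number zero if $n=1$.

\begin{lemma}\label{lem:parallel} The link $L$ has an $F$--structure for which $\rho_L(\theta) = \rho_K(\lambda_1) + \rho_K(\lambda_2)$, where $\lambda_1$ and $\lambda_2$ are the eigenvalues of $\theta(xy)$.
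\end{lemma}
\begin{proof} Let $\Pi$ be a disk with two holes. Identify $\pi_1(\Pi)$ with $F$ so that the holes represent $x$ and $y$ and the outer boundary represents $xy$. Attach $B^{n+1} \times \Pi$ to $M_K \times [0,1]$ by identifying the part over the outer boundary with the copy of $B^{n+1} \times S^1$ added in the surgery. The result is a cobordism from $M_K$ to $M_L$. Abelianizing $\pi_1(M_K)$ defines a map from its fundamental group to $F$, and this restricts to an $F$--structure on $L$.

The cobordism is built on $M_K$ with a single 1--handle, so its twisted and untwisted signatures vanish. On $M_K$, the representation is the sum of the characters given by $\lambda_1$ and $\lambda_2$. Now apply~\eqref{eq:aps}.
\end{proof}

For each $u \in F$ there is a polynomial $P_u(X,Y,Z)$ such that
$$\tr \theta(u) = P_u\big(\tr\theta(x), \tr\theta(y), \tr\theta(xy)\big)$$
for all $\theta \colon F \to SL_2(\cc)$; see~\cite{horowitz}. For a special endomorphism $\xi$, put $p_\xi(s) = P_{\xi(xy)}(2,0,s)$. For $k \ge 1$, write $\varphi_k$ for $\varphi_w$ with $w = yx^k$.

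\begin{lemma}\label{lem:trace} For special $\xi$ and $\zeta$, the polynomial $p_\xi$ is not constant and $p_{\xi\zeta} = p_\zeta \circ p_\xi$. Moreover, $p_{\varphi_k}(s) = s + k^2s^3$.
\end{lemma}
\begin{proof} Let $\kappa = Z^2 - XYZ + X^2 + Y^2 - 4$. If $X = a + a^{-1}$ and $Y = b + b^{-1}$, the roots of $\kappa$ as a polynomial in $Z$ are $ab + (ab)^{-1}$ and $ab^{-1} + a^{-1}b$. They are generically distinct, and both arise from diagonal representations. For a diagonal representation, $\xi(xy)$ and $xy$ have the same image. Hence $\kappa$ divides $P_{\xi(xy)} - Z$. Since $\kappa(2,0,s) = s^2$, we get $p_\xi(s) \equiv s \pmod{s^2}$, so $p_\xi$ is not constant.

For $s \ne 0$, the traces $(2,0,s)$ are realized by
$$\theta(x) = \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad \theta(y) = \begin{pmatrix} 0 & -s^{-1} \\ s & 0 \end{pmatrix}.$$
Because $\xi$ is special, $\theta\xi$ has traces $(2,0,p_\xi(s))$. This gives the composition formula.

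Finally, $\tr(\theta(x)T) = \tr T + T_{21}$ for any matrix $T$. We apply this to
$$T = \theta\varphi_k(y) = \begin{pmatrix} 0 & -s^{-1} \\ s & ks \end{pmatrix} \begin{pmatrix} 0 & -s^{-1} \\ s & 0 \end{pmatrix} \begin{pmatrix} ks & s^{-1} \\ -s & 0 \end{pmatrix},$$
which has trace zero and lower left entry $s + k^2s^3$.
\end{proof}

Let $L_k$ be the link $L^w$ of Lemma~\ref{lem:band} for $w = yx^k$, and let $f_k$ be its $F$--structure. All the $L_k$ are boundary links concordant to $L$. Theorem~\ref{thm:main} is thus a consequence of the following.

\begin{theorem} If $k, l \ge 1$ and there is a special concordance from $L_k$ to $L_l$, then $k = l$.
\end{theorem}
\begin{proof} Let $g \colon \pi_1(W_C) \to F$ be the given homomorphism. By Lemma~\ref{lem:factor}, it restricts on the two ends to $\xi f_k$ and $\zeta f_l$, where $\xi$ and $\zeta$ are special endomorphisms. We apply Lemma~\ref{lem:generic}(a) three times: to $g$, and to the homomorphisms of Lemma~\ref{lem:band} composed with $\xi$ and with $\zeta$. For almost every $\theta \in U(2)^2$ this gives
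\begin{equation}\label{eq:chain}
\rho_L(\theta \xi \varphi_k) = \rho_{L_k}(\theta \xi) = \rho_{L_l}(\theta \zeta) = \rho_L(\theta \zeta \varphi_l).
\end{equation}

Put $u = \xi\varphi_k(xy)$ and $v = \zeta\varphi_l(xy)$. Both words have exponent sum one in $x$. Thus, multiplying $\theta(x)$ by $z \in \circle$ multiplies $\theta(u)$ and $\theta(v)$ by $z$. By Fubini's theorem, for almost every $\theta$ the modified representation satisfies~\eqref{eq:chain} for almost every $z$. Multiply by $z^{-j}$ and integrate over $z$. By Lemma~\ref{lem:parallel}, the result is
$$c_j \tr \theta(u^j) = c_j \tr \theta(v^j).$$
By continuity, $\tr\theta(u^j) = \tr\theta(v^j)$ for every $\theta \in U(2)^2$.

Near the identity, the trace of an element of $SU(2)$ is determined by the trace of its $j$th power. So $\tr\theta(u) = \tr\theta(v)$ on a nonempty open subset of $SU(2)^2$. Such a set is Zariski dense in $SL_2(\cc)^2$, and the equality holds there too. By Lemma~\ref{lem:trace}, the nonconstant polynomials $a = p_\xi$ and $b = p_\zeta$ satisfy
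\begin{equation}\label{eq:cubic}
a + k^2a^3 = b + l^2b^3.
\end{equation}
In particular $\deg a = \deg b$. Differentiating gives
$$(1 + 3k^2a^2)\,a' = (1 + 3l^2b^2)\,b'.$$
If $1 + 3k^2a^2$ and $1 + 3l^2b^2$ were relatively prime, the first would divide $b'$, a nonzero polynomial of smaller degree. They therefore have a common root $s_0$. At $s_0$, Equation~\eqref{eq:cubic} reads $\frac{2}{3}a(s_0) = \frac{2}{3}b(s_0)$. Since $k^2a(s_0)^2 = l^2b(s_0)^2 = -\frac{1}{3}$, we conclude that $k = l$.
\end{proof}

\end{document}
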